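\documentclass[12pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,float}
\usepackage[authoryear,round]{natbib}
\usepackage[hidelinks]{hyperref}
\floatstyle{ruled}
\newfloat{algorithm}{tbp}{loa}
\floatname{algorithm}{Algorithm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{aspt}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\renewcommand{\labelenumi}{(\alph{enumi})}
\newcommand{\calX}{\mathcal X}
\newcommand{\calH}{\mathcal H}
\newcommand{\calF}{\mathcal F}
\newcommand{\calB}{\mathcal B}
\newcommand{\calN}{\mathcal N}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\bff}{\mathbf f}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ldim}{Ldim}
\DeclareMathOperator{\err}{err}
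\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}

\title{Near-Optimal Mistake Bounds for\\ Differentially Private Online Learning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A class of Littlestone dimension $d$ can be learned online with $d$ mistakes. Under differential privacy (DP), the optimal dependence on $d$ has been open: the known upper bound over $T$ rounds is $\widetilde O(d^{9.5}\log T)$, and the known lower bounds are linear in $d$. We show that the correct exponent is $3/2$. For every class of dimension $d$, we construct an $(\eps,\delta)$-DP learner that makes $\widetilde O((d^{3/2}+d\log T)/\eps)$ expected mistakes on any realizable sequence fixed in advance. The main ingredient of the construction is a 1-Lipschitz safety score that certifies the stability of a data-dependent distribution over hypotheses. We also construct a class of at most $2^d$ hypotheses on which every private learner, proper or not, makes $\widetilde\Omega(d^{3/2}/\eps)$ expected mistakes. Hence privacy has a polynomial cost in online learning, in contrast to the nearly linear sample complexity of private PAC learning. The lower bound also settles, up to logarithmic factors, the regret of private prediction from experts in the realizable case.
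\end{abstract}
\noindent\textbf{Keywords:} Differential privacy, Littlestone dimension, Minimax optimality, Online learning, Safety score.

\section{Introduction}
A deployed classifier is often updated as new records arrive, and each published version may reveal something about the earlier records. Private online learning is the basic model for this situation. Let $\calH$ be a class of functions from a domain $\calX$ to $\{\pm1\}$. In round $t=1,\ldots,T$, the learner publishes a hypothesis $f_t:\calX\to\{\pm1\}$ and then receives an example $z_t=(x_t,y_t)$. It makes a mistake if $f_t(x_t)\ne y_t$. The learner is \emph{$(\eps,\delta)$-DP} if its output sequences $(f_t)$ and $(f_t')$ on any two inputs that differ in one example satisfy
\begin{equation}\label{eqn:DP}
P((f_1,\ldots,f_T)\in\calB)\le e^{\eps}P((f'_1,\ldots,f'_T)\in\calB)+\delta
\end{equation}
for every event $\calB$. Privacy is required on all inputs. Accuracy is required on sequences that are fixed in advance and labeled by a member of $\calH$.

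Without privacy, the optimal number of mistakes is of the order of the Littlestone dimension $d$ of $\calH$ \citep{littlestone}. \citet{golowich} showed that finite dimension also suffices under \eqref{eqn:DP}, with a mistake bound that is logarithmic in $T$ and doubly exponential in $d$. \citet{lyu} improved this to $\widetilde O(d^{9.5}\log T)$, the best general bound that we know of. Lower bounds show that growth in $T$ is unavoidable \citep{cohen,dmitriev}, and the strongest has order $d\log T$ \citep{li}. In the batch setting, \citet{moran} recently proved that $O(d\log d)$ examples suffice for private PAC learning. This leaves a natural question: what is the optimal dependence on $d$ online, and is it also nearly linear?

The main difficulty for upper bounds is instability. Littlestone's algorithm predicts from the set of hypotheses consistent with the past, and one example can change its prediction at many points. For a finite class, the exponential mechanism \citep{mcsherry} removes this instability, but its cost depends on $\log|\calH|$. A cost that depends only on $d$ calls for candidates that are chosen using the data. The appearance of a new candidate may then expose the example that produced it.

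The Score-Test-Release (STR) framework of \citet{shen}, a development of propose-test-release \citep{dworklei}, addresses a similar difficulty in statistical estimation. It uses a perturbation analysis to find one regularity statistic that controls the sensitivity of an estimator, and turns this statistic into a Lipschitz safety score. Our analysis has a similar form. The object to be stabilized here is a distribution over hypotheses, and the regularity statistic is the total weight of a list of candidates. Changes in the resulting score control changes in the distribution. Since one example moves the score by at most one, each release is private. Since the score is monotone and has a small range, few releases are needed.

Our contributions are as follows.
\begin{enumerate}
\item We construct a safety score for every class of finite Littlestone dimension. Its range is nearly linear in $d$ and does not depend on $|\calX|$, $|\calH|$ or $T$.
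\item We give an $(\eps,\delta)$-DP online learner whose expected number of mistakes is
\[
O\Big(\frac{d^{3/2}\log^2(2d/\delta)+d\log(2d/\delta)\log T}{\eps}\Big).
\]
\item We prove a lower bound of order $d^{3/2}/(\eps\log(d/\eps))$ for all learners. It holds for a class with at most $2^d$ members, and for $\delta$ as large as $\eps^2/\sqrt d$. To our knowledge, it is the first lower bound for this problem that is superlinear in $d$.
\end{enumerate}

Several earlier ideas enter the upper bound. For $N$ experts, one of which has zero loss, \citet{asi} obtain regret $\widetilde O(\eps^{-1}\log^{3/2}N)$ up to logarithmic factors in $T$. They redraw an expert from the exponential mechanism whenever a sparse-vector test detects many mistakes, and we use the same schedule. Our candidate lists are related to the irreducible classes of \citet{ghazi} and the decompositions of \citet{lyu}. We measure the complexity of a list by a variant of the specifying sets of \citet{hegedus}. \citet{moran} also run an exponential mechanism over data-dependent candidates. Our construction is self-contained, and we claim no new result for PAC learning.

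The lower bound belongs to the family of fingerprinting and score attacks \citep{bun,cai}. \citet{jain} obtained lower bounds for continual release by embedding a batch problem into a stream. Two additional obstacles arise here. The stream must be realizable by a small class, and the learner outputs arbitrary functions instead of parameter estimates. We handle the first with a hidden path in a binary tree, and the second with a Gaussian covariance identity.

\subsection{Roadmap and notations}
Section~\ref{sec:score} constructs the safety score. Section~\ref{sec:online} gives the learner and its guarantees, and Section~\ref{sec:lower} gives the lower bound. Complete proofs are in the supplementary material.

Let $\calF=\{\pm1\}^{\calX}$. For a finite collection $A$ of examples, $\err_A(f)$ counts the examples that $f$ mislabels, with multiplicity, and $[A]=\{f\in\calF:\err_A(f)=0\}$. A complete binary tree, with a point of $\calX$ at each internal node and labels $\pm1$ on its two outgoing edges, is \emph{shattered} by $G\subseteq\calF$ if every root-to-leaf path is consistent with a member of $G$. The largest depth of such a tree is $\Ldim(G)$, with $\Ldim(\emptyset)=-1$. In particular, $\Ldim(G)\le\log_2|G|$ for nonempty $G$. Throughout, $\calH$ is nonempty, $\Ldim(\calH)\le d$ for an integer $d\ge1$, $0<\eps\le1$ and $0<\delta<1$. We write $(u)_+=\max\{u,0\}$. In our bounds, tildes hide powers of $\log(2d/(\eps\delta))$.

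\section{A safety score for Littlestone classes}\label{sec:score}
We first attach a measure to every subclass of $\calH$ and study how it changes when the subclass shrinks. We then smooth its total mass into a Lipschitz score.

\subsection{Perturbation analysis: stable weights}
When $\calH$ is finite, the counting measure on a subclass can only decrease as examples arrive. The following proposition retains this property up to a small error, with total mass controlled by $d$.

\begin{proposition}\label{pro:weights}
Let $M\ge144d^4$ be an integer. There are finitely supported measures $\mu_G$ on $\calF$, one for each $G\subseteq\calH$, whose total masses $\beta(G)=\mu_G(\calF)$ satisfy the following.
\begin{enumerate}
\item $\beta(\emptyset)=0$, and $1\le\beta(G')\le\beta(G)\le M^{3d}$ whenever $\emptyset\ne G'\subseteq G$.
\item If every member of $G$ labels $x$ by $y$, then so does every $f$ with $\mu_G(f)>0$.
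\item If $G'\subseteq G$, then $\sum_f(\mu_{G'}(f)-\mu_G(f))_+\le\beta(G)/M$.
\end{enumerate}
\end{proposition}

As an illustration, consider the functions on an infinite domain that equal $+1$ at exactly one point. No finite list contains them all, so a positive example may introduce a new candidate. The construction gives each of these functions weight $1$, and gives the constant function $-1$ weight $2M^2$. A new candidate is then negligible compared with the mass already present. In general, a function receives $M$ times the weight of the rivals that $d+1$ of its labels cannot exclude.

\subsection{Constructing the safety score}
One example can reduce $\beta$ by a large factor. We remove such jumps by subsampling, a standard way to amplify privacy \citep{kasivis}. Fix $0<\lambda\le1/2$. For a finite multiset $S$ of examples, let $S^\lambda$ retain each entry independently with probability $\lambda$.

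\begin{defn}[Safety score]\label{def:score}
Let $\pi_S=\E\,\mu_{\calH\cap[S^\lambda]}$ and $Z_S=\pi_S(\calF)$. The release distribution and the safety score of $S$ are
\[
P_S=\frac{\pi_S}{Z_S},\qquad \gamma(S)=\frac{\log(Z_\emptyset/Z_S)}{\log(1/(1-\lambda))}.
\]
\end{defn}
The subsample is empty with positive probability. Hence $Z_S>0$, even if no member of $\calH$ is consistent with $S$. We write $S+U$ for the union of multisets.

\begin{proposition}\label{pro:score}
For all $S$, $U$, all examples $z,z'$ and all $\calB\subseteq\calF$, the following hold.
\begin{enumerate}
\item \emph{(Lipschitz property)} $\gamma(S)\le\gamma(S+z)\le\gamma(S)+1$.
\item \emph{(Certificate)} With $\Delta=\gamma(S+U)-\gamma(S)$,
\begin{equation}\label{eqn:certificate}
(1-\lambda)^{\Delta}P_{S+U}(\calB)\le\E_{f\sim P_S}\big[\one\{f\in\calB\}(1-\lambda)^{\err_U(f)}\big]+1/M.
\end{equation}
\item \emph{(One release)} $P_{S+z}(\calB)\le e^{4\lambda}P_{S+z'}(\calB)+2/M$.
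\item \emph{(Range)} If $\calH\cap[S]\ne\emptyset$, then $1\le Z_S\le M^{3d}$.
\end{enumerate}
\end{proposition}

In \citet{shen}, a large score certifies that a point estimate is stable. Here a small \emph{increment} of the score certifies that a distribution is stable. We use \eqref{eqn:certificate} in two ways. When $U$ is a single example, it yields the privacy bound (c). When $U$ is a long stretch of future examples over which the score moves little, it shows that a draw from $P_S$ has a good chance of predicting $U$ well.

\section{Private online learning}\label{sec:online}
\subsection{Formulating the learner}
The learner stores examples in a buffer and publishes a draw from the release distribution. It counts the mistakes of this draw and applies the logistic test of STR to the count. If the test does not fire, the learner keeps its hypothesis, which corresponds to the ``no reply'' output. Since the test is repeated, its threshold has a random offset, as in the sparse vector technique \citep{dworkroth}. We set
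\begin{gather*}
M=\lceil(300d^2/\delta)^2\rceil,\qquad R=\lceil32d\log_2M\rceil,\qquad \eta=\eps/6,\\
\lambda=\frac{\eps}{16\sqrt{2R\log(4/\delta)}},\qquad \tau=\frac3\lambda+\frac{\log(80T)}{\eta},
\end{gather*}
and write $\sigma(u)=e^u/(1+e^u)$. Details are in Algorithm~\ref{alg:online}.

\begin{algorithm}[!ht]
\caption{Private online learning}\label{alg:online}
\textbf{Require:} Class $\calH$, dimension bound $d$, horizon $T$, privacy parameters $\eps,\delta$.\\
\textbf{Ensure:} An $(\eps,\delta)$-DP sequence $f_1,\ldots,f_T$.\\[4pt]
Set $S=\emptyset$, $k=1$, $c=0$. Draw $f\sim P_\emptyset$, and draw $\xi$ with density $\frac\eta2e^{-\eta|\xi|}$.\\
For $t=1,\ldots,T$:
\begin{enumerate}
\item[1:] Publish $f_t=f$ and receive $z_t=(x_t,y_t)$.
\item[2:] \textbf{(Score)}. Add $z_t$ to $S$ and update $\pi_S$ and $Z_S$. If $f(x_t)\ne y_t$, increase $c$ by one.
\item[3:] \textbf{(Test)}. Draw $I_t\sim\mathrm{Bernoulli}\big(\sigma(\eta(c-\tau-\xi))\big)$.
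\item[4:] \textbf{(Release)}. If $I_t=0$, keep $f$. If $I_t=1$:
\begin{itemize}
\item if $k=R$, reset $S=\emptyset$ and $k=0$;
\item draw a new $f\sim P_S$ and a new $\xi$, increase $k$ by one, and set $c=0$.
\end{itemize}
\end{enumerate}
\end{algorithm}

We call the rounds that use one draw of $f$ an \emph{epoch}, and the rounds between resets of $S$ a \emph{phase}. A phase has at most $R$ epochs.

\begin{theorem}\label{thm:privacy}
Algorithm~\ref{alg:online} is $(\eps,\delta)$-DP.
\end{theorem}
\begin{proof}[Proof sketch]
An example affects the tests of only one epoch, at a privacy cost of $3\eta$. It affects at most $R$ releases, each of which is $(4\lambda,2/M)$-DP by Proposition~\ref{pro:score}. Advanced composition completes the argument.
\end{proof}

\subsection{Performance analysis}
The mistake bound uses the standard realizable model with an oblivious adversary.

\begin{aspt}\label{aspt:real}
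The sequence $z_1,\ldots,z_T$ is fixed before the learner is run, and some $h\in\calH$ satisfies $h(x_t)=y_t$ for all $t$.
\end{aspt}

By \eqref{eqn:certificate}, each epoch has a constant probability of lasting until $Z_S$ has halved or the stream has ended. At most $3d\log_2M$ halvings are possible in a phase. We therefore expect $O(R)$ epochs, each with $O(\tau)$ mistakes.

\begin{theorem}\label{thm:upper}
Under Assumption~\ref{aspt:real}, Algorithm~\ref{alg:online} satisfies
\[
\E\sum_{t=1}^T\one\{f_t(x_t)\ne y_t\}\le8R\tau\le C\bigg(\underbrace{\frac{d^{3/2}\log^2(2d/\delta)}{\eps}}_{\mathrm{(I)}}+\underbrace{\frac{d\log(2d/\delta)\log T}{\eps}}_{\mathrm{(II)}}\bigg),
\]
where $C$ is an absolute constant.
\end{theorem}

Term (II) pays for hiding the times of the updates. At constant $\eps$, it agrees with the order $d\log T$ of the lower bound in \citet{li}, up to the factor $\log(2d/\delta)$. Term (I) pays for using each example in about $d$ releases. The next section shows that this cost is also necessary.

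\begin{remark}
The learner is improper and is not claimed to be computationally efficient. Theorem~\ref{thm:upper} does not cover examples that are chosen in response to the published hypotheses.
\end{remark}

\section{Minimax lower bound}\label{sec:lower}
\subsection{Formulating the hard instance}\label{subsec:instance}
We build $B$ small learning problems, called blocks, and force the learner to solve each of them again in each of $D$ stages. Set
\[
D=\lfloor d/2\rfloor,\quad J=\lceil d/\eps\rceil^3,\quad B=\Big\lfloor\frac{d}{2\log_2J}\Big\rfloor,\quad m=\Big\lfloor\frac{B}{200\eps\sqrt D}\Big\rfloor,\quad n=Dm.
\]
Let $\Omega=\{0,1\}^D\times\{1,\ldots,J\}$ and $\calX=\{1,\ldots,B\}\times\{\pm1\}^{\Omega}$. The class consists of the functions
\[
h_{a,b}(i,v)=v_{(a,b_i)},\qquad a\in\{0,1\}^D,\quad b\in\{1,\ldots,J\}^B.
\]
It has at most $2^DJ^B\le2^d$ members, because all blocks share the path $a$.

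The stream is generated in advance. Draw $a$ uniformly, and draw independent $\theta_1,\ldots,\theta_B\sim\calN(0,I_\Omega)$. Let $\Omega_r$ be the set of $(a',j)\in\Omega$ such that $a'$ agrees with $a$ in its first $r$ bits. Stage $r=1,\ldots,D$ consists of $m$ consecutive rounds. In each such round $t$, independently draw a uniform block $i_t$, a uniform label $y_t$ and $\zeta_t\sim\calN(0,I_\Omega)$. Put $u_t=\theta_{i_t}+\zeta_t$ and $x_t=(i_t,v_r(y_t,u_t))$, where
\[
v_r(y,u)_\omega=\begin{cases}y\sgn(u_\omega),&\omega\in\Omega_r,\\ 1,&\omega\notin\Omega_r.\end{cases}
\]

\subsection{The cost of privacy}
To predict well in block $i$ during stage $r$, the learner needs information about $\theta_i$ on $\Omega_r$. Each stage discards a random half of these coordinates. Information that was published earlier therefore loses its value, and the learner must keep returning to its data. This suggests that each block needs about $\sqrt D/\eps$ examples.

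\begin{theorem}\label{thm:lower}
There are absolute constants $c_0,d_0>0$ such that the following holds. Suppose $d\ge d_0$, $2^{-\sqrt d}\le\eps\le1$, $\delta\le\eps^2/\sqrt d$ and $T\ge d^{3/2}/\eps$. For every $(\eps,\delta)$-DP learner for the class in Section~\ref{subsec:instance}, there is a sequence satisfying Assumption~\ref{aspt:real} on which
\[
\E\sum_{t=1}^T\one\{f_t(x_t)\ne y_t\}\ge\frac n4\ge\frac{c_0\,d^{3/2}}{\eps\log(d/\eps)}.
\]
\end{theorem}

Combining Theorems~\ref{thm:privacy}--\ref{thm:lower} gives the minimax rate.

\begin{corollary}
Under the conditions of Theorem~\ref{thm:lower}, suppose also that $\log T\le\sqrt d$. The optimal expected number of mistakes of an $(\eps,\delta)$-DP learner, in the worst case over classes of Littlestone dimension at most $d$, is $\widetilde\Theta(d^{3/2}/\eps)$.
\end{corollary}

A private algorithm for prediction from experts becomes a private learner when it is given the losses $\one\{h(x_t)\ne y_t\}$, $h\in\calH$. Thus, in the same parameter range with $N=2^d$, Theorem~\ref{thm:lower} gives regret $\widetilde\Omega(\eps^{-1}\log^{3/2}N)$ even when one expert has zero loss. The bound of \citet{asi} is therefore optimal up to logarithmic factors.

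\begingroup\small
\begin{thebibliography}{99}
\bibitem[Adler and Taylor(2007)]{adler} R.~J. Adler and J.~E. Taylor. \emph{Random Fields and Geometry}. Springer, 2007.
\bibitem[Asi et~al.(2023)]{asi} H.~Asi, V.~Feldman, T.~Koren, and K.~Talwar. Near-optimal algorithms for private online optimization in the realizable regime. In \emph{ICML}, 2023.
\bibitem[Boucheron et~al.(2013)]{boucheron} S.~Boucheron, G.~Lugosi, and P.~Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.
\bibitem[Bun et~al.(2014)]{bun} M.~Bun, J.~Ullman, and S.~Vadhan. Fingerprinting codes and the price of approximate differential privacy. In \emph{STOC}, 2014.
\bibitem[Cai et~al.(2021)]{cai} T.~T. Cai, Y.~Wang, and L.~Zhang. The cost of privacy: Optimal rates of convergence for parameter estimation with differential privacy. \emph{The Annals of Statistics}, 49(5):2825--2850, 2021.
\bibitem[Cohen et~al.(2024)]{cohen} E.~Cohen, X.~Lyu, J.~Nelson, T.~Sarl\'os, and U.~Stemmer. Lower bounds for differential privacy under continual observation and online threshold queries. In \emph{COLT}, 2024.
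\bibitem[Dmitriev et~al.(2024)]{dmitriev} D.~Dmitriev, K.~Szab\'o, and A.~Sanyal. On the growth of mistakes in differentially private online learning: A lower bound perspective. In \emph{COLT}, 2024.
\bibitem[Dwork and Lei(2009)]{dworklei} C.~Dwork and J.~Lei. Differential privacy and robust statistics. In \emph{STOC}, 2009.
\bibitem[Dwork and Roth(2014)]{dworkroth} C.~Dwork and A.~Roth. The algorithmic foundations of differential privacy. \emph{Foundations and Trends in Theoretical Computer Science}, 9(3--4):211--407, 2014.
\bibitem[Ghazi et~al.(2021)]{ghazi} B.~Ghazi, N.~Golowich, R.~Kumar, and P.~Manurangsi. Sample-efficient proper PAC learning with approximate differential privacy. In \emph{STOC}, 2021.
\bibitem[Golowich and Livni(2021)]{golowich} N.~Golowich and R.~Livni. Littlestone classes are privately online learnable. In \emph{NeurIPS}, 2021.
\bibitem[Heged\H{u}s(1995)]{hegedus} T.~Heged\H{u}s. Generalized teaching dimensions and the query complexity of learning. In \emph{COLT}, 1995.
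\bibitem[Jain et~al.(2023)]{jain} P.~Jain, S.~Raskhodnikova, S.~Sivakumar, and A.~Smith. The price of differential privacy under continual observation. In \emph{ICML}, 2023.
\bibitem[Kasiviswanathan et~al.(2011)]{kasivis} S.~P. Kasiviswanathan, H.~K. Lee, K.~Nissim, S.~Raskhodnikova, and A.~Smith. What can we learn privately? \emph{SIAM Journal on Computing}, 40(3):793--826, 2011.
\bibitem[Li et~al.(2024)]{li} B.~Li, W.~Wang, and P.~Ye. The limits of differential privacy in online learning. In \emph{NeurIPS}, 2024.
\bibitem[Littlestone(1988)]{littlestone} N.~Littlestone. Learning quickly when irrelevant attributes abound: A new linear-threshold algorithm. \emph{Machine Learning}, 2(4):285--318, 1988.
\bibitem[Lyu(2026)]{lyu} X.~Lyu. Private learning of Littlestone classes, revisited. In \emph{STOC}, 2026.
\bibitem[McSherry and Talwar(2007)]{mcsherry} F.~McSherry and K.~Talwar. Mechanism design via differential privacy. In \emph{FOCS}, 2007.
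\bibitem[Moran and Yan(2026)]{moran} S.~Moran and C.~Yan. Nearly linear private learning of Littlestone classes. arXiv:2610.23160, 2026.
\bibitem[Shen et~al.(2026)]{shen} T.~Shen, X.~T. Tong, and W.~Wang. A general framework for optimal differentially private estimation. arXiv:2605.03264, 2026.
\end{thebibliography}
\endgroup

\clearpage
\section*{Supplementary Material}
\appendix
\numberwithin{equation}{section}

\section{Proof for the safety score}
\subsection{Construction of the weights}
Call a finite set $F\subseteq\calF$ \emph{$\kappa$-small} if, for every $g\in\calF$, there are at most $\kappa$ points such that each $f\in F\setminus\{g\}$ differs from $g$ at one of them. Singletons are $1$-small. Subsets of $\kappa$-small sets are $\kappa$-small, and the union of two $\kappa$-small sets is $2\kappa$-small. For $w:\calF\to\{0,1,2,\ldots\}\cup\{\infty\}$, put
\[
w(F)=\sum_{f\in F}w(f),\qquad \|w\|_\kappa=\sup\{w(F):F\text{ is $\kappa$-small}\}.
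\]
The function $w\one_E$ equals $w$ on $E$ and zero elsewhere. For $G\subseteq\calH$, define
\begin{equation}\label{eqn:operator}
(\Phi_Gw)(f)=\max\Big\{\one\{f\in G\},\ M\min_{A:\,|A|\le d+1,\ f\in[A]}\|w\one_{[A]\setminus\{f\}}\|_{2M}\Big\}.
\end{equation}
All values are integers or infinite, so minima and finite suprema are attained. The operator is monotone in $w$. By the Knaster--Tarski theorem it has a least fixed point $w_G$, which is also the least $w$ with $\Phi_Gw\le w$. If $G'\subseteq G$, then $\Phi_{G'}w_G\le\Phi_Gw_G=w_G$, and hence
\begin{equation}\label{eqn:monotone}
w_{G'}\le w_G.
\end{equation}

\begin{lemma}\label{lem:bounded}
Let $\ell(A)=\Ldim(G\cap[A])$. Set $b_{-1}=0$ and $b_r=M^{3r}$ for $r\ge0$. Then $w=w_G$ satisfies
\begin{equation}\label{eqn:invariant}
\|w\one_{[A]}\|_{2M}\le b_{\ell(A)}\qquad\text{whenever }|A|+\ell(A)\le d.
\end{equation}
\end{lemma}
\begin{proof}
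The least fixed point is reached by transfinite iteration of $\Phi_G$ from $w=0$, taking suprema at limit stages. Property \eqref{eqn:invariant} holds for $w=0$. It is a family of bounds on finite sums, so it passes to increasing suprema. It remains to show that it passes from $w$ to $w'=\Phi_Gw$.

We use induction on $r=\ell(A)$. Every $A$ in \eqref{eqn:invariant} has $|A|\le d+1$. If $r=-1$, then $[A]$ contains no member of $G$ and $w$ vanishes on $[A]$. By \eqref{eqn:operator}, $w'$ vanishes there too.

Let $r\ge0$. For each $x$, at least one of the two subclasses of $G\cap[A]$ obtained by fixing the label of $x$ has dimension below $r$. Otherwise a tree of depth $r+1$ would be shattered. Hence there is $g\in\calF$ such that $A_x=A\cup\{(x,-g(x))\}$ has $\ell(A_x)\le r-1$ for all $x$. In particular, $|A_x|+\ell(A_x)\le d$.

If $F$ is $2M$-small, then $(F\cap[A])\setminus\{g\}$ is covered by at most $2M$ of the sets $[A_x]$. The assumption on $w$ and the induction hypothesis on $w'$ therefore give
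\[
\|w\one_{[A]\setminus\{g\}}\|_{2M}\le2Mb_{r-1},\qquad \|w'\one_{[A]\setminus\{g\}}\|_{2M}\le2Mb_{r-1}.
\]
If $g\in[A]$, the first bound and \eqref{eqn:operator} give $w'(g)\le\max\{1,2M^2b_{r-1}\}$. In any case,
\[
\|w'\one_{[A]}\|_{2M}\le\max\{1,2M^2b_{r-1}\}+2Mb_{r-1}\le b_r.\qedhere
\]
\end{proof}

The next lemma shows that doubling the allowed complexity of a list adds almost no weight.

\begin{lemma}\label{lem:saturation}
For every $G\subseteq\calH$, $\|w_G\|_{2M}\le(1+1/M)\|w_G\|_M$.
\end{lemma}
\begin{proof}
Write $w=w_G$. Let $F$ be $2M$-small, and discard its members of weight zero. We prove the following claim by induction on $j\ge0$. For every nonempty $E\subseteq F$ with $w(E)<2^j$, there is a finite $E'\subseteq\calF$ such that
\begin{enumerate}
\item[(i)] whenever all members of $E$ give a point the same label, all members of $E'$ give it that label;
\item[(ii)] $w(E)\le(1+1/M)w(E')$;
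\item[(iii)] $E'$ is $j(d+2)$-small.
\end{enumerate}
The case $j=0$ is vacuous, since positive weights are at least one.

For $j\ge1$, let $f$ be a pointwise majority vote of $E$ with weights $w$. Since $w$ is a fixed point of \eqref{eqn:operator}, there is $A=\{(x_i,f(x_i)):i\le k\}$ with $k\le d+1$ and $\|w\one_{[A]\setminus\{f\}}\|_{2M}\le w(f)/M$. As $E$ is $2M$-small,
\begin{equation}\label{eqn:leaf}
w(E\cap[A])\le(1+1/M)w(f).
\end{equation}
Let $E_i$ contain the members of $E$ whose first disagreement with $f$ among $x_1,\ldots,x_k$ is at $x_i$. By the choice of $f$, $w(E_i)\le w(E)/2<2^{j-1}$. Take $E_i'$ from the induction hypothesis, with $E_i'=\emptyset$ if $E_i=\emptyset$. Put $E'=\{f\}\cup E_1'\cup\cdots\cup E_k'$.

Property (i) holds for $f$ and is inherited by each $E_i'$. Also by (i), every member of $E_i'$ first disagrees with $f$ at $x_i$. The union defining $E'$ is therefore disjoint, and (ii) follows from \eqref{eqn:leaf} and the induction hypothesis.

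For (iii), fix $g\in\calF$. If $g\in[A]$, the points $x_1,\ldots,x_k$ separate $g$ from all the $E_i'$, and one more point separates it from $f$ unless $g=f$. Otherwise, $g$ first disagrees with $f$ at some $x_i$. The same $k$ points then separate $g$ from $E'\setminus E_i'$, and $(j-1)(d+2)$ further points handle $E_i'$. This proves the claim.

Lemma~\ref{lem:bounded} with $A=\emptyset$ gives $w(F)\le M^{3d}$. If $F$ is nonempty, apply the claim to $E=F$ with $j=\lfloor3d\log_2M\rfloor+1$. Since
\[
j(d+2)\le12d^2\log_2M\le12d^2\sqrt M\le M,
\]
the resulting set is $M$-small. Hence $w(F)\le(1+1/M)\|w\|_M$.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:weights}}
\begin{proof}
For each $G$, fix an $M$-small set $F_G$ of maximum $w_G$-weight, and let $\mu_G=w_G\one_{F_G}$. Then $\beta(G)=\|w_G\|_M$.

Part (a) follows from \eqref{eqn:monotone}, the bound $w_G\ge\one_G$, and Lemma~\ref{lem:bounded} with $A=\emptyset$. For (b), apply Lemma~\ref{lem:bounded} to $A=\{(x,-y)\}$, which has $\ell(A)=-1$.

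For (c), \eqref{eqn:monotone} shows that $\mu_{G'}\le\mu_G$ on $F_G$. The set $F_G\cup F_{G'}$ is $2M$-small, so Lemma~\ref{lem:saturation} gives
\[
\sum_f(\mu_{G'}(f)-\mu_G(f))_+\le w_G(F_{G'}\setminus F_G)\le\|w_G\|_{2M}-\|w_G\|_M\le\frac{\beta(G)}M.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{pro:score}}
\begin{proof}
The subsample omits $z$ with probability $1-\lambda$, and $\beta$ is monotone. Hence
\begin{equation}\label{eqn:oneexample}
\pi_{S+z}\ge(1-\lambda)\pi_S,\qquad(1-\lambda)Z_S\le Z_{S+z}\le Z_S,
\end{equation}
which proves (a).

For (b), let $G=\calH\cap[S^\lambda]$ and $G'=G\cap[U^\lambda]$, with independent subsamples. By Proposition~\ref{pro:weights}(b), $\mu_{G'}$ is supported on $[U^\lambda]$. Proposition~\ref{pro:weights}(c) then gives
\[
\mu_{G'}(\calB)\le\mu_G(\calB\cap[U^\lambda])+\beta(G)/M.
\]
A fixed $f$ lies in $[U^\lambda]$ with probability $(1-\lambda)^{\err_U(f)}$. Take expectations, divide by $Z_S$, and use $Z_{S+U}/Z_S=(1-\lambda)^\Delta$ to obtain \eqref{eqn:certificate}.

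For (c), parts (a) and (b) give $P_{S+z}(\calB)\le(P_S(\calB)+1/M)/(1-\lambda)$. By \eqref{eqn:oneexample}, $P_S(\calB)\le P_{S+z'}(\calB)/(1-\lambda)$. Combine these bounds and use $(1-\lambda)^{-1}\le\min\{2,e^{2\lambda}\}$.

For (d), the class $\calH\cap[S^\lambda]$ is always nonempty, so Proposition~\ref{pro:weights}(a) applies.
\end{proof}

\section{Proof for private online learning}
\subsection{Proof of Theorem~\ref{thm:privacy}}
\begin{proof}
Let $\mathbf z$ and $\mathbf z'$ differ only in round $t_0$. We prove privacy of the transcript consisting of all test outcomes and all draws of $f$. Let $Q$ and $Q'$ be its laws on the two inputs. Let $\bar Q$ be its law when the counter $c$ is computed from $\mathbf z'$ but the buffer $S$ is filled from $\mathbf z$.

\emph{Step 1: the tests.} The probability of a transcript is a product of one factor for each draw and one factor for the tests of each epoch. Under $Q$ and $\bar Q$, only the test factor of the epoch containing $t_0$ can differ. Let $c_u$ and $c_u'$ be the two counters in round $u$ of this epoch, so that $|c_u-c'_u|\le1$. If the epoch begins after round $s$ and its test fires in round $t$, the factor under $Q$ is
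\[
\int\frac\eta2e^{-\eta|\xi|}\,\sigma(\eta(c_t-\tau-\xi))\prod_{s<u<t}\big(1-\sigma(\eta(c_u-\tau-\xi))\big)\,d\xi.
\]
Replace $c$ by $c'$ and $\xi$ by $\xi+1$. No term of the product decreases. The density shrinks by a factor of at most $e^\eta$. The firing probability shrinks by a factor of at most $e^{2\eta}$, since $\log\sigma$ is 1-Lipschitz. If the test never fires, the same argument applies without the firing term. Thus $Q\le e^{3\eta}\bar Q=e^{\eps/2}\bar Q$.

\emph{Step 2: the releases.} We use advanced composition \citep[Theorem 3.20]{dworkroth}: for any $\delta'>0$, an adaptive composition of $R$ mechanisms, each $(\eps_0,\delta_0)$-DP, is $(\eps',R\delta_0+\delta')$-DP with
\[
\eps'=\eps_0\sqrt{2R\log(1/\delta')}+R\eps_0(e^{\eps_0}-1).
\]
The processes $\bar Q$ and $Q'$ use the same tests. They differ only in the draws made while round $t_0$ is in the buffer, and there are at most $R$ of these. By Proposition~\ref{pro:score}(c), we may take $\eps_0=4\lambda$ and $\delta_0=2/M$. With $\delta'=\delta/4$, we get
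\[
\eps'\le\frac\eps4+2R\eps_0^2\le\frac\eps2,\qquad R\delta_0\le\frac{66d}{\sqrt M}\le\frac\delta4,
\]
where we used $R\le33d\sqrt M$. Hence, for every event $\calB$,
\[
Q(\calB)\le e^{\eps/2}\big(e^{\eps/2}Q'(\calB)+\delta/2\big)\le e^\eps Q'(\calB)+\delta.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}
\begin{proof}
Condition on a phase beginning after round $s_0$. For $s_0\le t\le T$, let $S_t=\{z_{s_0+1},\ldots,z_t\}$ and $Z_t=Z_{S_t}$. By Assumption~\ref{aspt:real} and Proposition~\ref{pro:score}, $(Z_t)$ is a deterministic nonincreasing sequence in $[1,M^{3d}]$.

\emph{Step 1: progress in one epoch.} Condition on an epoch of this phase beginning after round $s$, before its $f$ and $\xi$ are drawn. Let $u\le T$ be the last round with $Z_u\ge Z_s/2$, and let $U=\{z_{s+1},\ldots,z_u\}$. Call the epoch \emph{good} if its test does not fire in rounds $s+1,\ldots,u$, and \emph{bad} otherwise. Taking $\calB=\calF$ in \eqref{eqn:certificate} gives
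\[
\frac12\le\frac{Z_u}{Z_s}\le P\big(\err_U(f)\le3/\lambda\big)+e^{-3}+\frac1M.
\]
So $\err_U(f)\le3/\lambda$ with probability at least $0.45$. Independently, $\xi\ge-2/\eta$ with probability at least $0.93$. On these two events, each test up to round $u$ fires with probability at most $e^2/(80T)\le1/(10T)$. The epoch is therefore good with probability at least $0.45\cdot0.93\cdot0.9>1/3$.

\emph{Step 2: the number of epochs.} If the test of a good epoch fires in round $t$, then $Z_t<Z_s/2$. This can happen at most $3d\log_2M\le3R/32$ times in a phase. A reset requires $R$ firings, and hence at least $29R/32$ bad epochs. The expected number of bad epochs in a phase is at most $2R/3$. By Markov's inequality, the phase ends in a reset with probability at most $64/87<3/4$. Thus the expected number of phases is at most $4$, and the expected number of epochs is at most $4R$.

\emph{Step 3: conclusion.} Once $c\ge\tau+\xi$, every test fires with probability at least $1/2$. Conditionally on the past, the expected number of mistakes in an epoch is therefore at most $\tau+\E|\xi|+3=\tau+1/\eta+3\le2\tau$. Summing over the epochs gives $8R\tau$. Finally, $R=O(d\log(2d/\delta))$ and $\tau=O((\sqrt{R\log(4/\delta)}+\log T)/\eps)$.
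\end{proof}

\section{Proof for the lower bound}
\subsection{Technical tools}
We use two standard results. The first is the Gaussian covariance identity \citep[Section 2.1]{adler}. If $\theta,W$ are independent standard Gaussian vectors and $\varphi,g$ are smooth and bounded with bounded derivatives, then
\begin{equation}\label{eqn:covariance}
\mathrm{Cov}(\varphi(\theta),g(\theta))=\E\langle\nabla\varphi(\theta),\mathcal Vg(\theta)\rangle,\quad
\mathcal Vg(\theta):=\int_0^1\E_W\nabla g\big(s\theta+\sqrt{1-s^2}\,W\big)\,ds.
\end{equation}
The second is the Efron--Stein inequality \citep[Theorem 3.1]{boucheron}. If $Y$ is a square-integrable function of independent variables and $Y_j$ is any square-integrable function of all of them except the $j$-th, then $\Var(Y)\le\sum_j\E(Y-Y_j)^2$.

Our Gaussian vectors have dimension exponential in $d$. We work with square roots of probabilities so that this dimension does not multiply $\delta$.

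\begin{lemma}\label{lem:hellinger}
Let $q_0,q_1$ be distributions on a finite set that satisfy the $(\eps,\delta)$-DP inequality in both directions. Let $L\ge1$, $\delta\le\eps^2/L$ and $q=(1-1/L)q_0+q_1/L$. Then $\sum(\sqrt q-\sqrt{q_0})^2\le20\eps^2/L^2$.
\end{lemma}
\begin{proof}
Let $\rho=(q_1-e^\eps q_0)_++(q_0-e^\eps q_1)_+$. Then $\sum\rho\le2\delta$, and $|q-q_0|\le(2\eps q_0+\rho)/L$ pointwise. Where $\rho\le2\eps q_0$ and $q_0>0$,
\[
(\sqrt q-\sqrt{q_0})^2\le(q-q_0)^2/q_0\le16\eps^2q_0/L^2.
\]
Elsewhere, $(\sqrt q-\sqrt{q_0})^2\le|q-q_0|\le2\rho/L$. The sum is at most $16\eps^2/L^2+4\delta/L$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}
\begin{proof}
We have $\log_2J\le3\log_2(2d/\eps)=O(\sqrt d)$ and $\eps\log_2J=O(\log d)$. For sufficiently large $d_0$, this gives $1\le B\le D$ and $m\ge1$. Consequently,
\[
n\ge\frac{B\sqrt D}{400\eps}=\Omega\Big(\frac{d^{3/2}}{\eps\log(d/\eps)}\Big),\qquad n+1\le\frac{d^{3/2}}\eps\le T,\qquad 1\le K:=\frac nB\le\frac{\sqrt D}{200\eps}.
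\]
Run the learner on the random stream of Section~\ref{subsec:instance}. Its first $n$ hypotheses $\mathbf F=(f_1,\ldots,f_n)$ take values in a finite set and are an $(\eps,\delta)$-DP function of the stream. Let $K_i$ be the number of rounds with $i_t=i$. This count is binomial, with $\E K_i=K$ and $\E K_i^2\le2K^2$.

\emph{Step 1: the stream is usually realizable.} Condition on $a$ and the block indices. Fix a block $i$ and an option $j\le J$. The $(a,j)$ coordinate of $u_t$ is positive in all rounds of block $i$ exactly when that coordinate of $\theta_i$ exceeds those of the $K_i$ vectors $-\zeta_t$. By symmetry, this has probability $1/(K_i+1)$. These events are independent over $j$. Hence, except with probability $Be^{-J/(n+1)}\le de^{-d}\le1/10$, every block $i$ has such an option $b_i$. Since $(a,b_i)\in\Omega_r$ for all $r$, the hypothesis $h_{a,b}$ then labels the whole stream correctly.

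\emph{Step 2: the advantage as a smooth function.} Fix $a$ and an output sequence $\bff=(f_1,\ldots,f_n)$. For a block $i$ and a round $t$ in stage $r$, define
\[
\phi_{t,i}(u)=\frac12\sum_{y=\pm1}y\,f_t(i,v_r(y,u)),\qquad g_{t,i}(\theta)=\E_{\zeta\sim\calN(0,I_\Omega)}\phi_{t,i}(\theta+\zeta).
\]
The function $\phi_{t,i}$ is bounded by one, is odd almost everywhere, and depends only on the coordinates in $\Omega_r$. So $|g_{t,i}|\le1$, and $g_{t,i}$ has mean zero under $\calN(0,I_\Omega)$. Its gradient $\E[\phi_{t,i}(\theta+\zeta)\zeta]$ has norm at most one and is supported on $\Omega_r$. The field $\mathcal Vg_{t,i}$ inherits these last two properties.

Put $g_{\bff,i}=n^{-1}\sum_tg_{t,i}$. The triple $(i_t,y_t,\zeta_t)$ is independent of $(a,\theta_1,\ldots,\theta_B,f_t)$, so
\begin{equation}\label{eqn:advantage}
\frac1n\sum_{t=1}^n\E[y_tf_t(x_t)]=\frac1B\sum_{i=1}^B\E\,g_{\mathbf F,i}(\theta_i).
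\end{equation}
From now on, fix $i$ and write $\theta=\theta_i$, $g_\bff=g_{\bff,i}$ and $V_\bff=\mathcal Vg_\bff$.

\emph{Step 3: different stages are nearly orthogonal.} Write $V_{\mathbf F}(\theta)=D^{-1}\sum_rY_r$, where $Y_r$ is the average of $\mathcal Vg_{t,i}(\theta)$ over stage $r$. The vector $Y_r$ has norm at most one and is supported on $\Omega_r$. It is determined by $\theta$, the first $r$ bits of $a$, and the hypotheses published up to stage $r$. These variables are jointly independent of the later bits of $a$. For $r'>r$, each coordinate of $\Omega_r$ therefore lies in $\Omega_{r'}$ with conditional probability $2^{-(r'-r)}$. Hence
\[
\E\langle Y_r,Y_{r'}\rangle\le\E\|Y_r\one_{\Omega_{r'}}\|\le2^{-(r'-r)/2},
\]
and
\begin{equation}\label{eqn:orthogonal}
\E\|V_{\mathbf F}(\theta)\|^2\le\frac1D\Big(1+2\sum_{k\ge1}2^{-k/2}\Big)\le\frac6D.
\end{equation}

\emph{Step 4: privacy bounds a gradient.} Condition on $a$, all block indices, all labels, and the Gaussian vectors of the other blocks. The vector $\theta$ remains standard Gaussian, and each $g_\bff$ is now a fixed function. Let $L=\lceil\sqrt D\rceil$, so that $L\ge2$ and $\delta\le\eps^2/L$.

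For each round $t$ of block $i$, generate $u_t$ by drawing $L$ independent candidates from $\calN(\theta,I_\Omega)$ and selecting one uniformly. This does not change the law of the stream. Let $q(\bff)$ be the probability that $\mathbf F=\bff$ given all $K_iL$ candidates. It depends on $\theta$ only through the candidates. Define
\[
\psi_\bff(\theta)=\E\big[\sqrt{q(\bff)}\,\big|\,\theta\big],\qquad \nu_\bff(\theta)=\Var\big(\sqrt{q(\bff)}\,\big|\,\theta\big).
\]
Then
\begin{equation}\label{eqn:split}
P(\mathbf F=\bff\mid\theta)=\psi_\bff(\theta)^2+\nu_\bff(\theta).
\end{equation}

Consider one candidate. We have $q=(1-1/L)q_0+q_1/L$, where $q_1$ and $q_0$ are the output laws given that this candidate is, or is not, selected. The law $q_0$ does not depend on this candidate. Couple the selections in all other rounds. Then $q_0$ and $q_1$ are mixtures, with equal weights, of output laws on neighboring streams, so they satisfy the DP inequality in both directions. Given $\theta$, the candidates are independent. The Efron--Stein inequality and Lemma~\ref{lem:hellinger} give
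\begin{equation}\label{eqn:variance}
\sum_\bff\nu_\bff(\theta)\le K_iL\cdot\frac{20\eps^2}{L^2}=\frac{20K_i\eps^2}{L}.
\end{equation}

Let $\Sigma\sim\calN(0,K_iL\,I_\Omega)$ be the sum of the deviations of the candidates from $\theta$. Differentiating their joint density gives
\[
\nabla\psi_\bff(\theta)=\E\big[(\sqrt{q(\bff)}-\psi_\bff(\theta))\Sigma\,\big|\,\theta\big].
\]
Applying Cauchy--Schwarz in each unit direction yields $\|\nabla\psi_\bff\|^2\le K_iL\,\nu_\bff$. Therefore
\begin{equation}\label{eqn:gradient}
\sum_\bff\|\nabla\psi_\bff(\theta)\|^2\le20K_i^2\eps^2.
\end{equation}

\emph{Step 5: conclusion.} The functions $\psi_\bff$ and $g_\bff$ are Gaussian averages of bounded functions, so they are smooth with bounded derivatives. Since $g_\bff$ has mean zero, \eqref{eqn:covariance} gives
\[
\E_\theta[\psi_\bff^2g_\bff]=2\,\E_\theta[\psi_\bff\langle\nabla\psi_\bff,V_\bff\rangle].
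\]
Use \eqref{eqn:split} and $|g_\bff|\le1$, and average over the variables conditioned on in Step 4. By Cauchy--Schwarz,
\[
\E\,g_{\mathbf F}(\theta)\le\E\sum_\bff\nu_\bff+2\Big(\E\sum_\bff\|\nabla\psi_\bff\|^2\Big)^{1/2}\Big(\E\sum_\bff\psi_\bff^2\|V_\bff\|^2\Big)^{1/2}.
\]
By \eqref{eqn:split}, the last expectation is at most $\E\|V_{\mathbf F}(\theta)\|^2$. Now \eqref{eqn:orthogonal}, \eqref{eqn:variance} and \eqref{eqn:gradient} imply
\[
\E\,g_{\mathbf F}(\theta)\le\frac{20K\eps^2}{L}+2\sqrt{40K^2\eps^2\cdot\frac6D}\le\frac{51K\eps}{\sqrt D}\le\frac{51}{200}.
\]
This holds for every block. By \eqref{eqn:advantage}, the expected number of mistakes in the first $n$ rounds is at least $\frac n2(1-\frac{51}{200})>0.37n$. By Step 1, nonrealizable streams contribute at most $0.1n$. Some fixed realizable stream therefore causes at least $n/4$ expected mistakes. Repeating its last example extends it to a realizable sequence of length $T$.
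\end{proof}

\end{document}
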